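\documentclass{llncs}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{algorithm}
\usepackage{algpseudocode}

\def\cost{\mathit{cost}}
\def\OPT{\mathit{OPT}}
\def\rem{\mathit{rem}}
\def\eps{\varepsilon}
\def\E{\mathbb{E}}

\title{On the Total Flow Time Problem with Identical Machines}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}

\maketitle

\begin{abstract}
The flow time of a job is the time between its release and its completion.
The Total Flow Time Problem with Identical Machines is: given $n$ jobs and $m$
machines, find a preemptive schedule, with migration allowed, that minimizes the
sum of the flow times.

The problem is NP-hard for two machines. To our knowledge, the best approximation
ratio for it has remained the $O(\log\min\{P,n/m\})$ bound of
[Leonardi and Raz, STOC 1997], where $P$ is the ratio between the largest and the
smallest job size. No online algorithm does asymptotically better.

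We show that offline algorithms do. We give a polynomial-time
$O(\log Q/\log\log Q)$-approximation for every $m$, where $Q=\min\{P,n\}$, and a
polynomial-time $(1+\eps)$-approximation for $m=\Omega(\eps^{-3}\log^5(n/\eps))$.
We also give a quasi-polynomial-time approximation scheme for arbitrary $m$.
\end{abstract}

\section{Introduction}

Deciding which of the waiting jobs to serve is a central task of any system in
which requests arrive over time, and the usual measure of success is the time a
request spends in the system. On one machine, the total of these times is
minimized by always running the job with the shortest remaining processing time
(SRPT). On several machines this rule can go wrong. Finishing short jobs first may
leave too few jobs to keep all machines busy. The lost capacity turns into a
backlog, and such a backlog can build up at every scale of job sizes.

We study how much of this loss can be avoided when the jobs are known in advance.

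\smallskip
\noindent
{\sc The Total Flow Time Problem with identical machines}

{\em Input}: A number $m$ of machines and $n$ jobs. Job $j$ has a rational release
date $r_j\ge0$ and a rational size $p_j>0$.

{\em Output}: A schedule that processes each job $j$ for $p_j$ time units after
$r_j$ and minimizes $\sum_j(C_j-r_j)$, where $C_j$ is the completion time of $j$.
At any moment a machine runs at most one job, and a job runs on at most one
machine. A job may be interrupted and resumed on any machine.

\smallskip
In the standard notation this is $P\,|\,r_j,\mathit{pmtn}\,|\sum F_j$. We write
$\cost(x)$ for the total flow time of a schedule $x$ and $\OPT$ for its minimum.
We put $P=p_{\max}/p_{\min}$ and $\Pi=\sum_jp_j$. We assume $m<n$, since otherwise
every job can have its own machine. Throughout, $1/\eps$ is a positive integer.

\smallskip
\noindent
{\bf Previous results and related work.}
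Du, Leung and Young \cite{DLY} proved that the problem is NP-hard for $m=2$.
Leonardi and Raz \cite{LR} showed that SRPT is an
$O(\log\min\{P,n/m\})$-approximation, and that no online algorithm, even a
randomized one, has an asymptotically better ratio. Schuurman and Woeginger
\cite{SW} included the offline approximability of the problem in their list of ten
open problems in scheduling. They also asked about weighted flow time on one
machine, for which a constant factor \cite{BGK,FKL} and then an approximation
scheme \cite{ARW} have been found. For identical machines with migration, we know
of no earlier improvement on the logarithmic ratio.

More is known when migration is forbidden. A logarithmic ratio is still possible
\cite{AALR}, and Bansal \cite{Bansal} gave a quasi-polynomial-time approximation
scheme for a constant number of machines. When $m$ is part of the input, Garg and
Kumar \cite{GK} proved that this variant is hard to approximate within
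$\Omega(\sqrt{\log P/\log\log P})$. The bound was raised to
$\Omega(\log^{1-\eps}P)$ in \cite{GKM}.

One step of our approach comes from a different problem. For searching in trees with
non-uniform costs, Cicalese, Keszegh, Lidick\'y, P\'alv\"olgyi and Valla
\cite{CKLPV} obtained an $O(\log n/\log\log n)$-approximation by combining two
steps. They replace a halving hierarchy, each level of which costs $O(\OPT)$, by a
hierarchy with logarithmic base. They also contract the input to a skeleton so
small that an exponential-time exact algorithm is affordable. We adapt the first
step in Section~\ref{sec:alg}, and the dynamic program in
Section~\ref{sec:skeleton} resembles the second.

Several other ingredients have precedents. Feasibility is tested with the flow
network of Horn \cite{Horn}. Our backlog estimate is a form of the volume argument
of \cite{LR}. Fractional flow time is a standard lower bound, used for example in
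\cite{GK}. Cutting a job where a prescribed part of it is done recalls the
$\alpha$-points of \cite{PSW}. Rounding to polynomially bounded data, and dynamic
programs that store a few remainders exactly and only the volume of the rest, are
familiar from \cite{CK,Bansal}.

\smallskip
\noindent
{\bf Our Result.}
Our first theorem shows that the logarithmic ratio can be beaten in polynomial
time. The ratio is read as $O(1)$ when $Q$ is bounded.

\begin{theorem}\label{thm:main}
For every $m$, the Total Flow Time Problem has a deterministic polynomial-time
$O(\log Q/\log\log Q)$-approximation algorithm, where $Q=\min\{P,n\}$.
\end{theorem}

With polylogarithmically many machines or more, almost no loss is necessary.

\begin{theorem}\label{thm:many}
There are a constant $C$ and a randomized algorithm that returns a
$(1+\eps)$-approximate schedule whenever $m\ge C\eps^{-3}\log^5(n/\eps)$. Its
expected running time is polynomial in the input length and in $1/\eps$.
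\end{theorem}

If Theorem~\ref{thm:many} does not apply with $\eps=1$, then
$\log n=O(\log(n/m))$. Hence the two theorems together give the ratio of
Theorem~\ref{thm:main} also with $Q=\min\{P,n/m\}$.

\begin{theorem}\label{thm:qptas}
For every $m$, a $(1+\eps)$-approximate schedule can be computed in expected time
$(n/\eps)^{O(\eps^{-5}\log^6(n/\eps))}$ times a polynomial in the input length.
\end{theorem}

Thus the problem is not APX-hard unless NP has randomized quasi-polynomial-time
algorithms, in contrast with the variant without migration. We do not obtain a
constant ratio in polynomial time for small $m$. That part of the question in
\cite{SW} is left open here, even for $m=2$.

\smallskip
\noindent
{\bf More about applications.}
The problem models a pool of equal servers between which tasks can be moved, with
the mean response time as the objective. The total flow time is also the integral
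over time of the number of unfinished jobs, so it measures holding costs and
buffer occupancy. Offline solutions serve in addition as benchmarks for online
policies on recorded traces. Theorem~\ref{thm:many} shows that for large pools this
benchmark can be approximated arbitrarily well.

\section{Basic lower and upper bounds}

In this section we reduce the problem to discrete time and record two lower bounds
on the optimum. We then show how to pay for a bounded number of extra unfinished
jobs, and we bound the length of a simple queue.

An instance is \emph{slotted} if all $r_j$ and $p_j$ are integers. \emph{Slot}
$\tau$ is the interval $[\tau,\tau+1)$. A \emph{plan} $x$ consists of amounts
$x_j(\tau)\in[0,1]$, finitely many of them nonzero, such that
\[
x_j(\tau)=0\ \text{ for }\tau<r_j,\qquad \sum_jx_j(\tau)\le m,\qquad
\sum_\tau x_j(\tau)\le p_j .
\]
A plan need not finish every job. The \emph{remainder} of $j$ after slot $\tau$ is
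$\rem_j(\tau)=p_j-\sum_{s\le\tau}x_j(s)$. Job $j$ is \emph{pending at} $\tau$ if
$r_j\le\tau$ and $\rem_j(\tau)>0$. Let $N_x(\tau)$ be the number of jobs pending at
$\tau$, and let $\rho(\tau)$ be the number of jobs with $r_j=\tau$.

A \emph{slotted schedule} is a plan with values in $\{0,1\}$ that finishes all
jobs. For such a schedule,
\begin{equation}\label{eq:cost}
\cost(x)=n+\sum_\tau N_x(\tau).
\end{equation}
A slot is \emph{full} if $m$ jobs run in it. The schedule is \emph{non-idling} if,
in every slot that is not full, all released unfinished jobs run.

\begin{lemma}\label{lem:fill}
From a plan $x$ one can compute a non-idling slotted schedule $\hat x$ with
$N_{\hat x}(\tau)\le N_x(\tau)$ for all $\tau$. The time needed is polynomial in
$\Pi$, the last release date and the number of slots spanned by $x$.
\end{lemma}

\begin{proof}
Build a network in which each job $j$ finished by $x$ has supply $p_j$. It has an
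arc of capacity $1$ to every slot from $r_j$ up to the slot in which $x$ finishes
it, and each slot can absorb $m$ units. The plan $x$ gives a feasible flow, so an
integral one exists. Use it to schedule these jobs, and append the other jobs at
the end.

Now scan the slots from left to right. While the current slot is not full, and some
released job runs in a later slot but not in this one, move the last unit of that
job to the current slot. No completion time increases, and the result is
non-idling.
\qed\end{proof}

\begin{proposition}\label{prop:round}
Every instance can be transformed in polynomial time into a slotted instance with
the same $n$ and $m$, no larger ratio $P$, and $p_{\max}\le4n^2/\eps$, such that:

(i) every non-idling slotted schedule ends by a time $H\le4n^4/\eps$;

(ii) a non-idling slotted schedule within a factor $\alpha\ge1$ of the best slotted
schedule yields an $\alpha(1+\eps)$-approximate schedule for the original instance.
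\end{proposition}

The proof is standard and is given in the appendix. From now on we consider such a
slotted instance, and $\OPT$ is the least cost of a slotted schedule. By
Lemma~\ref{lem:fill}, it is attained by a non-idling schedule, which uses only the
slots $0,\dots,H-1$.

The \emph{fractional flow time} of a slotted schedule $x$ is
\[
\Phi(x)=\sum_\tau\ \sum_{j:\,r_j\le\tau}\frac{\rem_j(\tau)}{p_j}
=\sum_j\sum_\tau\frac{\tau-r_j}{p_j}\,x_j(\tau).
\]

\begin{lemma}\label{lem:lower}
A slotted schedule $x^\circ$ that minimizes $\Phi$ within the horizon $H$ can be
computed in polynomial time. Moreover, $n+\Phi(x^\circ)\le\OPT$ and $\Pi\le\OPT$.
\end{lemma}

\begin{proof}
By the second formula for $\Phi$, finding $x^\circ$ is a minimum cost flow problem
with integral capacities between jobs and slots. By the first formula and
\eqref{eq:cost}, $n+\Phi(x)\le\cost(x)$ for every slotted schedule $x$. Finally,
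the flow time of job $j$ is at least $p_j$.
\qed\end{proof}

The next lemma says that having $A$ extra pending jobs at all times costs only
$A/m$ times the total size.

\begin{lemma}\label{lem:charge}
Let $x$ be a plan with $N_x(\tau)\le F(\tau)+A$ for all $\tau$, where $A\ge0$,
$F\ge0$ and $F(-1)=0$. Let $\ell$ be any function with
$0\le\ell(\tau)\le\min\{m,F(\tau-1)+\rho(\tau)\}$. Then
\[
\cost(\hat x)\le n+\sum_\tau F(\tau)+\Big(1+\frac Am\Big)\Pi-\sum_\tau\ell(\tau).
\]
\end{lemma}

\begin{proof}
The cost of $\hat x$ is $\Pi$ plus the total waiting time. Jobs wait only in full
slots. In a full slot $\tau$, the number of waiting jobs is
\[
N_{\hat x}(\tau-1)+\rho(\tau)-m\ \le\ \big(F(\tau-1)+\rho(\tau)-\ell(\tau)\big)+A .
\]
The term in parentheses is nonnegative for every $\tau$, so we may sum it over all
slots. The term $A$ is paid in at most $\Pi/m$ full slots.
\qed\end{proof}

\begin{definition}
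A \emph{queue} with parameters $u>0$ and $B\in\mathbb N$ consists of tasks with
sizes in $[u,2u]$, each with a release slot, and a capacity $c(\tau)\in[0,B]$ for
every slot. In each slot, the released unfinished tasks are considered in order of
release, with ties broken in a fixed way. Each task receives the minimum of $1$,
its remainder, and the capacity still unused.
\end{definition}

The \emph{backlog} $W(\tau)$ is the total remainder, after slot $\tau$, of the tasks
released so far. Let $a(\tau)$ be the total size of the tasks released in slot
$\tau$. For a function $f$ on slots we write $f(s,\tau]=f(s+1)+\dots+f(\tau)$.

\begin{lemma}\label{lem:queue}
For every $\tau$ there is an $s\in\{-1,\dots,\tau\}$ with
\[
W(\tau)\le2uB+a(s,\tau]-c(s,\tau].
\]
At most $B+W(\tau)/u$ tasks are pending at $\tau$.
\end{lemma}

\begin{proof}
Let $s\le\tau$ be the last slot whose capacity is not used up, or $s=-1$ if there
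is none. Every task pending at $s$ received a whole unit in slot $s$, so
$W(s)\le2uB$. All capacity in the slots $s+1,\dots,\tau$ is used, which gives the
first claim.

In any slot, the tasks that receive a positive amount and stay unfinished form an
initial segment of the queue. All of them but the last receive a whole unit, so
there are at most $B$ of them. A task never moves backwards in the queue. Hence at
most $B$ pending tasks have been started, and every other pending task has
remainder at least $u$.
\qed\end{proof}

\section{The Algorithm}\label{sec:alg}

We apply Proposition~\ref{prop:round} with $\eps=1$, so that $P\le4n^2$. Fix
$t=\max\{2,\lceil\sqrt{\log P}\,\rceil\}$ and $R=\lfloor\log_tP\rfloor+1$.

The analysis of SRPT groups the sizes by powers of $2$ and loses $O(m)$ pending
jobs in each group. We group them by powers of $t$, which leaves only $R$ groups.
This alone does not help, because a backlog of $m$ large jobs has the volume of
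$mt$ small ones. We therefore cut a tail off every job so that: (i) all tails in a
group have the same size, and a queue for them loses only $O(m)$ jobs; (ii) a job
that has not reached its tail contributes at least $1/t$ per slot to $\Phi$.

\smallskip
\noindent
{\bf Heads and tails.}
For $0\le i<R$ let $q_i=p_{\min}t^i$, and let \emph{range} $i$ consist of the jobs
with $q_i\le p_j<tq_i$. Compute the schedule $x^\circ$ of Lemma~\ref{lem:lower}. In
this section $\rem_j$ refers to $x^\circ$.

For a job $j$ in range $i$, the last $q_i$ units that $x^\circ$ processes form its
\emph{tail}, and the earlier units form its \emph{head}. Let $e_j$ be the slot
following the last unit of the head, or $e_j=r_j$ if the head is empty. Let
$c_i(\tau)$ be the number of tails of range $i$ that $x^\circ$ runs in slot $\tau$.

\smallskip
\noindent
{\bf Assembling the plan.}
The plan $y$ runs all heads exactly as $x^\circ$ does. The tails of range $i$ are
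served by a queue with $u=q_i$, $B=m$ and capacities $c_i$, in which the tail of
$j$ is released in slot $e_j$. In every slot, $y$ uses no more capacity than
$x^\circ$. The head and the tail of a job never run in the same slot. So $y$ is a
plan, and the algorithm returns $\hat y$.

\begin{algorithm}
\caption{Flow Time Algorithm}\label{alg}
\begin{algorithmic}[1]
\small
\State round the instance by Proposition~\ref{prop:round} with $\eps=1$, and compute $t$ and $R$
\State $x^\circ\gets$ slotted schedule of minimum fractional flow time
\For{$i=0,\dots,R-1$}
  \State cut every job of range $i$ into a head and a tail of size $q_i$
  \State copy the heads from $x^\circ$ to $y$
  \State $c_i(\tau)\gets$ number of tails of range $i$ run by $x^\circ$ in slot $\tau$
  \State serve these tails in $y$ by a queue with capacities $c_i$
\EndFor
\State \Return the schedule $\hat y$ given by Lemma~\ref{lem:fill}
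\end{algorithmic}
\end{algorithm}

\noindent
{\bf The approximation guarantee.}

\begin{lemma}\label{lem:apx}
We have $\cost(\hat y)\le(t+3R+1)\,\OPT$.
\end{lemma}

\begin{proof}
Fix a range $i$. Let $X(\tau)$ be the sum of $\rem_j(\tau)$ over its jobs with
$e_j\le\tau$. This is the backlog of tails in $x^\circ$, so
\[
a(s,\tau]-c_i(s,\tau]=X(\tau)-X(s)\le X(\tau).
\]
By Lemma~\ref{lem:queue}, at most $3m+X(\tau)/q_i$ tails of the range are pending
at $\tau$ in $y$. Any other job of the range that is pending in $y$ has
$r_j\le\tau<e_j$, and hence $\rem_j(\tau)/q_i\ge1$. We sum over the ranges and use
$1/q_i\le t/p_j$ to get
\begin{equation}\label{eq:count}
N_y(\tau)\le3mR+t\sum_{j:\,r_j\le\tau}\frac{\rem_j(\tau)}{p_j}.
\end{equation}
Consequently,
\begin{eqnarray}
\cost(\hat y)&\le&n+t\,\Phi(x^\circ)+(1+3R)\,\Pi\label{eq:a}\\
&\le&t\,\OPT+(1+3R)\,\OPT,\label{eq:b}
\end{eqnarray}
where
\begin{itemize}
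\item \eqref{eq:a} is Lemma~\ref{lem:charge} applied to \eqref{eq:count}, with
$A=3mR$ and $\ell=0$;
\item \eqref{eq:b} uses the two lower bounds of Lemma~\ref{lem:lower}. \qed
\end{itemize}
\end{proof}

Both $t$ and $R$ are $O(\log P/\log\log P)$, and rounding has made $P$ at most
$4Q^2$. The algorithm solves two flow problems and simulates $R$ queues on
$H\le4n^4$ slots, so it runs in polynomial time. Lemma~\ref{lem:apx} and
Proposition~\ref{prop:round} now give Theorem~\ref{thm:main}.

\section{Total flow time has an approximation scheme on many machines}
\label{sec:many}

The loss in Lemma~\ref{lem:queue} is proportional to $B$, the largest capacity of
the queue. In this section we arrange for all queues to have capacities far below
$m$. Let $L=\lfloor\log_2p_{\max}\rfloor+1$, and put
\[
\delta=\frac{\eps}{20L},\qquad b=\big\lceil2\delta^{-2}\ln(12L^2H^2)\big\rceil .
\]
We assume $m\ge48bL^2/\eps$. This threshold is $O(\eps^{-3}\log^5(n/\eps))$.

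\smallskip
\noindent
{\bf The linear program.}
A \emph{pattern} for job $j$ is a set $S$ of $p_j$ slots from
$\{r_j,\dots,H-1\}$, and its cost is $\max S+1-r_j$. We choose a distribution over
patterns for each job, so that every slot lies in at most $m$ patterns in
expectation and the expected total cost is minimum. An optimal schedule is a
feasible choice, so this minimum is at most $\OPT$.

The patterns of $j$ are the paths from $(r_j,p_j)$ to $(H,0)$ in the graph with
arcs $(\tau,v)\to(\tau+1,v)$ and $(\tau,v)\to(\tau+1,v-1)$. An arc costs $1$ if
$v>0$. So the distributions can be found by a linear program of polynomial size,
followed by a path decomposition.

For $0\le k<L$, \emph{class} $k$ consists of the jobs with $2^k\le p_j<2^{k+1}$.
When the jobs follow patterns drawn from these distributions, let
\begin{itemize}
\item $c_k(\tau)$ be the expected number of jobs of class $k$ running in slot $\tau$;
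\item $n_k(\tau)$ be the expected number of jobs of class $k$ pending at $\tau$;
\item $V_k(\tau)$ be the expected total remainder of these pending jobs.
\end{itemize}
Then
\begin{equation}\label{eq:lp}
\sum_kc_k(\tau)\le m,\qquad V_k(\tau)\le2^{k+1}n_k(\tau),\qquad
n+\sum_\tau\sum_kn_k(\tau)\le\OPT .
\end{equation}

\noindent
{\bf The plan for one class.}
We schedule class $k$ within the capacities $c_k$. Fix $k$, put $\lambda=2^k$, and
write $c$ and $V$ for $c_k$ and $V_k$. A slot is \emph{heavy} if $c(\tau)\ge b$ and
\emph{light} otherwise.

Independently for each job $j$ of the class, we do the following. Draw a pattern
$S_j$, and let $u_j$ be the number of its light slots. If $u_j>0$, draw $\nu_j$
uniformly from these slots. Then, by an independent coin, declare $j$
\emph{pooled} with probability $\delta$ and \emph{planned} otherwise. The plan has
three parts.

\begin{enumerate}
\item A planned job runs in the heavy slots of its pattern.
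\item A planned job with $u_j>0$ has a task of size $u_j$, released in slot
$\nu_j$. It goes to the \emph{light queue} with index
$i=\lfloor\log_2u_j\rfloor\le k$. This queue has parameters $u=2^i$ and $B=b$. Its
capacity is $0$ in heavy slots, and in a light slot it is
\[
c^i(\tau)=\sum_j\Pr\big[\tau\in S_j\text{ and }2^i\le u_j<2^{i+1}\big].
\]
Note that $\sum_ic^i(\tau)=c(\tau)<b$ in light slots.
\item The pooled jobs enter one more queue, the \emph{pool}, at their release
dates. Its capacity $g(\tau)$ is $c(\tau)$ minus the amount that planned jobs
actually receive in slot $\tau$.
\end{enumerate}

To control this plan we use four families of random variables:
\begin{itemize}
\item $Y(\tau)$ is the number of planned jobs with $\tau\in S_j$;
\item $a^i(s,\tau]$ is the total size released to light queue $i$ in the slots
$s+1,\dots,\tau$;
\item $Z(\tau)$ is the number of planned jobs with $r_j\le\tau<\max S_j$;
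\item $U(\tau)$ is a sum over the planned jobs with $r_j\le\tau$. Job $j$
contributes the number of heavy slots of $S_j$ after $\tau$, plus $u_j$ if $u_j>0$
and $\nu_j>\tau$.
\end{itemize}

\begin{proposition}\label{prop:events}
With probability at least $1/2$, the following hold for all classes, all $i$ and
all $-1\le s<\tau<H$:

(i) $(1-2\delta)c(\tau)-b\le Y(\tau)\le c(\tau)$ if $\tau$ is heavy;

(ii) $a^i(s,\tau]\le c^i(s,\tau]+2^{i+1}b$;

(iii) $Z(\tau)\le n_k(\tau)+b$;

(iv) $(1-2\delta)V(\tau)-2\lambda b\le U(\tau)\le V(\tau)+2\lambda b$.
\end{proposition}

The proof is a Chernoff bound and appears in the appendix. The conditions can be
checked in polynomial time, so we repeat the random choices until they hold.

By (i) and part 2 of the construction, $0\le g(\tau)\le B_0$, where
$B_0=b+\lceil2\delta m\rceil$. So the pool is a queue with parameters $u=\lambda$
and $B=B_0$, and the class uses at most $c(\tau)$ in every slot. A planned job is
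served by part 1 only in heavy slots and by part 2 only in light slots, so it
receives at most one unit per slot. By \eqref{eq:lp}, the classes together form a
plan $y$.

\smallskip
\noindent
{\bf The approximation guarantee.}

\begin{lemma}\label{lem:class}
For every $\tau$, at most $(1+4\delta)n_k(\tau)+24bL+6\delta m$ jobs of class $k$
are pending at $\tau$ in $y$.
\end{lemma}

\begin{proof}
Nothing changes after slot $H-1$, and $n_k(H-1)=0$, so we may assume $\tau<H$.

By Lemma~\ref{lem:queue} and (ii), light queue $i$ always has backlog at most
$2^{i+2}b$ and at most $5b$ pending tasks. Together, the light queues have backlog
at most $8\lambda b$ and at most $5bL$ pending tasks. If a planned job is pending
and $\tau\ge\max S_j$, then its task has been released and is pending in a light
queue. By (iii), the number of pending planned jobs is therefore at most
\begin{equation}\label{eq:planned}
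n_k(\tau)+b+5bL .
\end{equation}

Let $U'(\tau)$ be the actual total remainder of the planned jobs released by slot
$\tau$. It equals $U(\tau)$ plus the backlog of the light queues. So (iv) gives
\begin{equation}\label{eq:U}
(1-2\delta)V(\tau)-2\lambda b\le U'(\tau)\le V(\tau)+10\lambda b ,
\end{equation}
and this also holds for $\tau=-1$, where $U'$ and $V$ vanish.

Consider the slots $s+1,\dots,\tau$. The total size of the jobs of the class
released in them, minus $c(s,\tau]$, is $V(\tau)-V(s)$. The total size of the
planned jobs released in them, minus the amount that planned jobs receive in them,
is $U'(\tau)-U'(s)$. Subtracting, the arrivals $a$ and the capacities $g$ of the
pool satisfy
\[
a(s,\tau]-g(s,\tau]=\big(V(\tau)-U'(\tau)\big)+\big(U'(s)-V(s)\big)
\le2\delta V(\tau)+12\lambda b ,
\]
where the inequality is \eqref{eq:U}. By Lemma~\ref{lem:queue} and \eqref{eq:lp},
the number of pending pooled jobs is at most
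\[
3B_0+2\delta V(\tau)/\lambda+12b\ \le\ 4\delta n_k(\tau)+15b+6\delta m+3 .
\]
Adding \eqref{eq:planned} and using $16b+3\le19bL$ proves the lemma.
\qed\end{proof}

We now apply Lemma~\ref{lem:charge} with
\[
F=(1+4\delta)\sum_kn_k,\qquad A=24bL^2+6\delta mL,\qquad \ell=\sum_kc_k .
\]
A job whose pattern contains $\tau$ is either released in slot $\tau$ or pending at
$\tau-1$ under that pattern. Hence $\ell(\tau)\le F(\tau-1)+\rho(\tau)$. Also
$\ell(\tau)\le m$ and $\sum_\tau\ell(\tau)=\Pi$. Using \eqref{eq:lp} and
$\Pi\le\OPT$, we obtain
\begin{eqnarray*}
\cost(\hat y)&\le&n+(1+4\delta)\sum_\tau\sum_kn_k(\tau)+\frac Am\,\Pi\\
&\le&\Big(1+4\delta+6\delta L+\frac{24bL^2}{m}\Big)\OPT\ \le\ (1+\eps)\,\OPT .
\end{eqnarray*}
Proposition~\ref{prop:round} loses another factor $1+\eps$. Replacing $\eps$ by
$\eps/3$ proves Theorem~\ref{thm:many}.

\section{Total flow time has a quasi-polynomial scheme for every $m$}
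\label{sec:skeleton}

It remains to treat instances with polylogarithmically many machines. We represent
the pending jobs by a skeleton of polylogarithmic size, in which a few jobs are
stored exactly and the others are contracted to a few volumes. We then optimize
exactly over sequences of skeletons.

\begin{proposition}\label{prop:dp}
A slotted schedule of cost at most $(1+2\eps)\OPT$ can be computed
deterministically in time $(n/\eps)^{O(m\eps^{-2}\log(n/\eps))}$.
\end{proposition}

Let $s_i=(1+\eps)^i$. A positive remainder has \emph{grade} $i$ if it lies in
$[s_i,s_{i+1})$. There are $G=O(\eps^{-1}\log(n/\eps))$ grades. Put $h=2m$ and
$M=hG(1+1/\eps)$.

\smallskip
\noindent
{\bf The skeleton.}
A \emph{skeleton} $(T,W)$ consists of a multiset $T$ of at most $M$ integers from
$[1,p_{\max}]$ and of integers $W_0,\dots,W_{G-1}$ from $[0,\Pi]$. The elements of
$T$ are the remainders of the \emph{tracked} jobs. The \emph{weight} of the
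skeleton is
\[
|T|+\sum_{i:\,W_i>0}\Big(h+\frac{W_i}{s_i}\Big).
\]
A \emph{move} in slot $\tau$ turns one skeleton into another in three steps.
\begin{enumerate}
\item Add to $T$ the sizes of the jobs released in slot $\tau$.
\item Decrease some elements of $T$ by $1$, deleting those that reach $0$, and
decrease each $W_i$ by a nonnegative integer. The total decrease must be at most
$m$.
\item Any number of times, remove from $T$ a \emph{batch} of $h$ elements of a
common grade $i$, and add their sum to $W_i$. At the end we must have $|T|\le M$.
\end{enumerate}
A \emph{run} makes one move in each of the slots $0,\dots,H-1$, starting and ending
with the empty skeleton. Its weight is the sum of the weights of the skeletons
reached by its moves.

\begin{lemma}\label{lem:expand}
From a run of weight $w$ one can compute a slotted schedule of cost at most $n+w$.
\end{lemma}

\begin{proof}
Associate the elements of $T$ with jobs, and process the tracked jobs as step 2
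prescribes. Give the amount subtracted from $W_i$ to the batches of grade $i$,
oldest first.

Suppose a batch was formed from remainders $v_1,\dots,v_h$ with sum $v$, and that
it is given the amount $z\le m$ in some slot. Then its $j$th job receives $zv_j/v$.
Since $v_j\le2s_i$ and $v\ge2ms_i$, this is at most $1$. So we obtain a plan, and
all jobs of a batch finish together.

After each slot, at most one batch of grade $i$ has been served and is unfinished.
Every job in an unserved batch of that grade has remainder at least $s_i$. Hence
the number of pending jobs is at most the weight of the current skeleton. The claim
follows from Lemma~\ref{lem:fill} and \eqref{eq:cost}.
\qed\end{proof}

\begin{lemma}\label{lem:contract}
There is a run of weight at most $(1+2\eps)(\OPT-n)$.
\end{lemma}

\begin{proof}
Let $x^*$ be an optimal non-idling schedule. We keep in $T$ the remainders under
$x^*$ of the pending jobs that have not been batched. We keep in $W_i$ the total
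remainder under $x^*$ of the jobs that were put into batches of grade $i$. Steps 1
and 2 simply follow $x^*$.

In step 3, as long as $|T|>M$, we look at the $hG$ tracked jobs that $x^*$ finishes
first. Some $h$ of them have the same grade, and these form a batch. When a job $j$
is batched, more than $M-hG=hG/\eps$ other tracked jobs finish no earlier than $j$.
They have been released, so from now on they are pending in $x^*$ whenever $j$ is.

Thus, if some $W_i$ is positive after slot $\tau$, then $N_{x^*}(\tau)\ge hG/\eps$.
The terms $h$ in the weight therefore add up to at most $\eps N_{x^*}(\tau)$. A job
batched in grade $i$ has remainder less than $(1+\eps)s_i$, so
\[
|T|+\sum_iW_i/s_i\le(1+\eps)N_{x^*}(\tau).
\]
Summing over $\tau$ and using \eqref{eq:cost} proves the lemma.
\qed\end{proof}

There are at most $(p_{\max}+1)^M(\Pi+1)^G$ skeletons. The outcome of a move is
determined by the at most $m$ elements that are decreased, the $G$ amounts
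subtracted from $W$, and the at most $M$ elements that stay in $T$. Such a choice
can be completed to a move exactly when, in each grade, the number of other elements
is divisible by $h$. So all moves can be enumerated in time $(n/\eps)^{O(M)}$, and
a run of minimum weight is found by a shortest path computation. Since
$M=O(m\eps^{-2}\log(n/\eps))$, Lemmas~\ref{lem:expand} and~\ref{lem:contract} give
Proposition~\ref{prop:dp}.

To prove Theorem~\ref{thm:qptas}, use Theorem~\ref{thm:many} if
$m\ge C\eps^{-3}\log^5(n/\eps)$. Otherwise use Propositions~\ref{prop:round}
and~\ref{prop:dp} with $\eps/5$ in place of $\eps$. In this case the exponent of
the running time is $O(\eps^{-5}\log^6(n/\eps))$.

\newpage
\appendix

\section*{Appendix}

\subsection*{The Proof of Proposition \ref{prop:round}}

\begin{proof}
Let $\eta=\eps p_{\max}/(4n^2)$. Round all sizes and release dates up to multiples
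of $\eta$, and use $\eta$ as the length of a slot. The largest size is unchanged
and spans $4n^2/\eps$ slots, so $P$ does not increase. In this proof, costs are
measured in the original time unit and $\OPT$ is the original optimum.

Take an optimal schedule for the original instance and delay it by $\eta$, so that
it respects the new release dates. At the completion of each job, insert an
interval of length $\eta$ in which only the added part of that job is processed,
and shift everything later. The amounts processed in the slots form a plan for the
rounded instance, in which the last slot of job $j$ ends by time $C_j+(n+2)\eta$.
By Lemma~\ref{lem:fill}, the best slotted schedule costs at most
$\OPT+n(n+2)\eta$.

Conversely, a schedule for the rounded instance gives one for the original instance
whose cost is larger by at most $n\eta$. An $\alpha$-approximate slotted schedule
thus yields cost at most
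\[
\alpha\big(\OPT+n(n+3)\eta\big)\le\alpha(\OPT+\eps p_{\max})\le\alpha(1+\eps)\OPT .
\]

Finally, let $\Pi'\le4n^3/\eps$ be the total rounded size, counted in slots. Move
the first release date to $0$. Shorten to $\Pi'$ every longer gap between
consecutive release dates. A non-idling schedule finishes all released jobs within
such a gap, so the non-idling schedules before and after this change correspond to
each other and have the same costs. They now end by time $H=n\Pi'\le4n^4/\eps$.
\qed\end{proof}

\subsection*{The Proof of Proposition \ref{prop:events}}

\begin{proof}
Let $X$ be a sum of independent random variables with values in $[0,w]$, and let
$\E X=(1-\delta)\mu$. We claim that for $z\ge0$,
\begin{eqnarray}
\Pr[X\ge\mu+wz]&\le&\exp\big(-\delta z-\delta^2\mu/(2w)\big),\label{eq:up}\\
\Pr[X\le(1-2\delta)\mu-wz]&\le&\exp(-\delta z).\label{eq:down}
\end{eqnarray}
By scaling we may take $w=1$. Convexity and independence give
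$\E e^{\theta X}\le\exp((e^\theta-1)\E X)$ for every real $\theta$. Markov's
inequality with $\theta=\delta$, together with $e^\delta(1-\delta)\le1-\delta^2/2$,
gives \eqref{eq:up}. With $\theta=-\delta$, together with
$(1-e^{-\delta})(1-\delta)\ge\delta(1-2\delta)$, it gives \eqref{eq:down}.

Each variable in the proposition is a sum of independent terms, one for each job.
A job is planned with probability $1-\delta$. Given $S_j$, each of its light slots
equals $\nu_j$ with probability $1/u_j$, so the expected size released in that slot
is $1$. The parameters are therefore as follows.
\[
\begin{array}{c|c|c|c|c}
X&\ Y(\tau)\ &\ a^i(s,\tau]\ &\ Z(\tau)\ &\ U(\tau)\ \\ \hline
\mu&c(\tau)&c^i(s,\tau]&n_k(\tau)&V(\tau)\\
w&1&2^{i+1}&1&2\lambda
\end{array}
\]
For the upper bound in (i) we use \eqref{eq:up} with $z=0$ and $\mu\ge b$. For all
other bounds we use $z=b$. Each inequality fails with probability at most
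$\exp(-\delta^2b/2)\le1/(12L^2H^2)$. There are at most $5H+LH^2$ inequalities per
class, hence at most $6L^2H^2$ in total. The union bound completes the proof.
\qed\end{proof}

\end{document}
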